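\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,mathtools,stmaryrd,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\lb}{\llbracket}
\newcommand{\rb}{\rrbracket}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}
\DeclareMathOperator{\logit}{logit}

\title{Delocalization of planar polymers without independence}
\author{Claude}
\date{Autonomous unpublished manuscript}

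\begin{document}

\begin{abstract}
We consider a directed polymer on the planar lattice in an environment that is only assumed to be stationary, integrable and of finite free energy. We prove that almost surely every bi-infinite Gibbs measure is carried by straight lines. No independence, mixing, finite energy or regularity of the limit shape is required, so the result covers quasi-periodic, layered and arbitrarily correlated media. It has a deterministic counterpart: in every bounded environment, the vertices at which some long polymer turns with appreciable probability have vanishing density, uniformly in the environment. We also rule out localized Gibbsian line ensembles with finitely many curves.

The proof uses a quantitative form of the grand monotone coupling of polymers with respect to their endpoints. The slack in the inequality behind this coupling defines a measure on pairs of endpoints. Stationarity bounds the amount of this measure seen from one vertex, while a nontrivial Gibbs measure would force it to diverge.
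\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

A directed polymer is a random walk path reweighted by the exponential of the energy it collects from an environment. It was introduced in \cite{HH} to describe a domain wall in a two-dimensional magnet with impurities. A basic question about such a wall is whether it can remain in a bounded region as its two endpoints are sent to infinity. If it can, then the model has a \emph{bi-infinite Gibbs measure}. At zero temperature the corresponding objects are bi-infinite geodesics.

A single attractive defect line can trap a polymer. A stationary environment that contains one defect contains infinitely many, and these compete with each other. The difficulty is that the endpoints may be chosen after the environment is revealed, and there are uncountably many ways to send them to infinity. One could imagine an environment with a continuum of defect directions, in which every defect is the only good route in its own direction. Known arguments against such scenarios use the independence of the weights, and often exact formulas for their effect.

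The first aim of this paper is to show that at positive temperature independence is irrelevant: \emph{no} stationary environment with finite free energy can trap a polymer. This is Theorem \ref{Main} in Section \ref{S1.1}. The second aim, pursued in Section \ref{S1.2}, is to derive two consequences. One holds for every individual bounded environment, and the other concerns several interacting curves.

\subsection{Bi-infinite polymers in stationary environments}\label{S1.1}

We write $\lb a,b\rb=[a,b]\cap\Z$. A \emph{vertex} is a pair $v=(r,z)\in\Z^2$, where $r$ is time and $z$ is position. A \emph{path} is a function $\gamma$ from an interval of $\Z$ to $\Z$ whose increments are $0$ (a \emph{flat} step) or $1$ (a \emph{diagonal} step). The map $(r,z)\mapsto(z,r-z)$ turns these into the usual up-right lattice paths. A path \emph{turns} at $(r,z)$ if $\gamma(r)=z$ and its steps just before and just after time $r$ are different. A bi-infinite path is \emph{straight} if it never turns. It is \emph{generic} if its turning times are unbounded both above and below.

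\begin{definition}\label{DefGibbs}
An \emph{environment} is a collection $\omega$ of real numbers $\omega(r,z,\sigma)$, one for each edge $(r,z)\to(r+1,z+\sigma)$ with $\sigma\in\{0,1\}$. The weight of a path $\eta$ on $\lb s,t\rb$ is
\[
w(\eta)=\exp\Big(\sum_{r=s}^{t-1}\omega\big(r,\eta(r),\eta(r+1)-\eta(r)\big)\Big).
\]
The \emph{partition function} $Z(s,x;t,y)$ is the total weight of the paths from $(s,x)$ to $(t,y)$. When it is positive, the \emph{polymer measure} $Q^{s,t}_{x,y}$ gives each of these paths probability $w(\eta)/Z(s,x;t,y)$.

A \emph{Gibbs measure} is a probability measure $\nu$ on bi-infinite paths such that, for all $s<t$, the conditional law of $\gamma|_{\lb s,t\rb}$ given $(\gamma(r): r\le s \text{ or } r\ge t)$ is $Q^{s,t}_{\gamma(s),\gamma(t)}$. Write $\nu(\eta)$ for the probability that $\gamma$ contains the finite path $\eta$. The Gibbs condition is equivalent to asking that $\nu(\eta)/w(\eta)$ depend only on the two end vertices of $\eta$.
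\end{definition}

Vertex weights are the special case in which $\omega$ does not depend on $\sigma$, and the inverse temperature is absorbed in $\omega$. Every probability measure on straight paths is a Gibbs measure in every environment.

\begin{definition}\label{Ass}
A random environment is \emph{stationary with finite free energy} if its law $\P$ is invariant under the translations of $\Z^2$, each $\omega(0,0,\sigma)$ is integrable, and there is $K<\infty$ such that
\begin{equation}\label{FE}
\E\big[\log Z(0,0;N,k)\big]\le KN\qquad\text{for all } N\ge1 \text{ and } k\in\lb 0,N\rb .
\end{equation}
\end{definition}

Our main result is the following.

\begin{theorem}\label{Main}
Let $\omega$ be stationary with finite free energy. There is an event of probability one on which every Gibbs measure is carried by straight paths.
\end{theorem}

\begin{remark}
Condition \eqref{FE} is automatic if $\omega$ is integrable and bounded above. Theorem \ref{Main} therefore applies to every bounded stationary field, for example to quasi-periodic potentials, to weights that are constant along rows, and to bounded functions of fields with arbitrarily long correlations. It applies to the bridges of a random walk in any stationary space-time environment whose transition probabilities have integrable logarithms. Condition \eqref{FE} also holds for independent, identically distributed vertex weights with more than two moments \cite{Martin}.
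\end{remark}

\begin{remark}
Stationarity cannot be dropped, as an example in Section \ref{S5.1} shows. Positive temperature is essential too, since in a constant environment every path is a geodesic.
\end{remark}

Theorem \ref{Main} contains a Liouville property for the discrete heat equation with a stationary potential.

\begin{corollary}\label{Liouville}
Let $\omega$ be stationary with finite free energy. Almost surely, whenever $f,g:\Z^2\to(0,\infty)$ satisfy
\begin{equation}\label{Heat}
f(t,y)=\sum_x f(s,x)Z(s,x;t,y),\qquad g(s,x)=\sum_y Z(s,x;t,y)g(t,y)\qquad\text{for all } s<t,
\end{equation}
the pairing $\langle f,g\rangle=\sum_z f(0,z)g(0,z)$ is infinite.
\end{corollary}

\begin{proof}
If the pairing is finite, then the formula
\begin{equation}\label{nufg}
\nu_{f,g}(\eta)=\frac{f(s,\eta(s))\,w(\eta)\,g(t,\eta(t))}{\langle f,g\rangle},\qquad \eta \text{ a path on } \lb s,t\rb,
\end{equation}
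is consistent by \eqref{Heat}. It defines a Gibbs measure which charges every finite path, including those that turn.
\end{proof}

\subsubsection{Comparison to previous literature}

Semi-infinite polymer measures were studied by Bakhtin and Li \cite{BL} in a model with Gaussian steps, and by Janjigian and Rassoul-Agha \cite{JR} on the lattice with independent weights. The latter paper excludes bi-infinite Gibbs measures that depend covariantly on the environment. Under a regularity assumption on the free energy it also excludes those with a prescribed deterministic direction.

The closest earlier result is due to Busani and Sepp\"al\"ainen \cite{BS}. They prove the conclusion of Theorem \ref{Main} for independent inverse-gamma weights, and they expect it to hold for general weight distributions. Their proof relies on the wandering exponent $2/3$ and on explicit stationary versions of that model. Neither input is available under Definition \ref{Ass}, which includes both constant environments and environments with strong long-range structure.

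For ergodic environments satisfying a mild additional hypothesis, Janjigian, Rassoul-Agha and Sepp\"al\"ainen \cite{JRS} recently showed that the extremal \emph{rooted} Gibbs measures form a closed and totally ordered set. Lemma \ref{Order} below is an elementary relative of that ordering. We do not use Busemann processes or a shape theorem.

At zero temperature, bi-infinite geodesics in fixed directions were studied in \cite{LN,DH}. All nontrivial ones were excluded for exponential last passage percolation in \cite{BHS,BBS}. A recent preprint \cite{OAI} announces their absence in planar first passage percolation with independent nonatomic weights under a moment condition. We do not use these results. Their conclusions fail for general stationary weights, so Theorem \ref{Main} has to rest on a mechanism that is specific to positive temperature.

\subsubsection{Method and its sources}

Our starting point is the grand monotone coupling of Barraquand, Corwin and Dimitrov \cite[Lemma 2.10]{BCD}. They realize the Gibbs measures of one curve, for all boundary data at once, as increasing functions of the same uniform variables. The monotonicity is derived from a two-by-two inequality between partition functions, of the kind that goes back to \cite{KM,Efron}. We use the coupling to slide the endpoints of a polymer until it is pulled out of a given window, and we keep track of the slack in the two-by-two inequality along the way. This slack is the logarithmic cross ratio
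\[
\chi(x,y)=\log\frac{Z(x,y)\,Z(x+1,y+1)}{Z(x,y+1)\,Z(x+1,y)}\ \ge 0,
\]
where we have suppressed the times. The argument has three parts.

First, $\chi$ is a mixed second difference, so its expected sums telescope. This bounds the amount of $\chi$ carried by polymers that turn at a given vertex. Second, pulling a polymer across a barrier that it crosses with probability $\epsilon$ consumes an amount of $\chi$ of order at least $\log(1/\epsilon)$. A Gibbs measure has barriers with arbitrarily small $\epsilon$. Third, one has to show that this amount is spent near one vertex, and is not spread over a family of neighboring Gibbs measures. The main tool here is that an endpoint of a polymer carries only a logarithmic amount of information.

Viewing cross ratios of distances as a measure on geodesics is familiar from the Liouville current and Crofton's formula, see \cite{Otal}. The comparison of a volume term with a boundary term is in the spirit of \cite{BK}. The third part is related to the entropy method for harmonic functions in stationary environments \cite{BDKY}.

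\subsubsection{Natural extensions}

We treat nearest-neighbor paths only. The two-by-two inequality also holds for log-concave steps on $\Z$ or $\R$, and it would be natural to extend Theorem \ref{Main} to that setting. We do not know whether \eqref{FE} can be removed. Our proof gives no rate of decay in Theorem \ref{Det} below, where we only prove a lower bound on the rate.

\subsection{Applications to deterministic environments and line ensembles}\label{S1.2}

For $v=(r,z)$ and $n\ge1$ let
\begin{equation}\label{Theta}
\Theta_n(v)=\max_{x,y}\ Q^{r-n,r+n}_{x,y}\big(\gamma\text{ turns at }v\big).
\end{equation}
The maximizing endpoints may depend on $\omega$ and on $v$. We count turns in order to discard straight paths. For $B>0$ put
\[
\delta_B(n)=\sup_{\omega,\Lambda}\ \frac1{|\Lambda|}\sum_{v\in\Lambda}\Theta_n(v),
\]
where the supremum is over \emph{all} environments with $|\omega|\le B$ and all squares $\Lambda\subset\Z^2$ of side length at least $n$.

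\begin{theorem}\label{Det}
The following statements hold.
\begin{enumerate}[label=\rm(\roman*)]
\item If $\omega$ is stationary with finite free energy, then almost surely $\Theta_n(v)\to0$ for every $v$.
\item For every $B>0$ we have $\delta_B(n)\to0$ as $n\to\infty$.
\item There is $c>0$ such that $\delta_{\log4}(n)\ge c/\log n$ for all large $n$.
\end{enumerate}
\end{theorem}

Part (ii) involves no random environment. It says that bounded weights, however they are designed, cannot pin long polymers at a positive fraction of the vertices. Part (iii) shows that no polynomial rate holds in this generality.

Our second application is to Gibbsian line ensembles, in the sense of \cite{CH,BCD}, placed in an environment. Fix $m\ge2$ and a nondecreasing function $H:\Z\to[0,\infty]$ which is finite on the negative integers and infinite on the positive ones. Non-intersecting paths correspond to $H=0$ on the negative integers and $H(0)=\infty$.

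\begin{definition}
An \emph{$H$-Gibbsian line ensemble} in the environment $\omega$ is a random family of bi-infinite paths $L_1,\dots,L_m$, with $H(L_{i+1}(r)-L_i(r))<\infty$ for all $i<m$ and $r\in\Z$, that has the following property. For all $i$ and $s<t$, given everything except $(L_i(r):s<r<t)$, the law of $L_i$ on $\lb s,t\rb$ has a density with respect to $Q^{s,t}_{L_i(s),L_i(t)}$ proportional to
\[
\exp\Big(-\sum_{s<r<t}\big[H(L_{i+1}(r)-L_i(r))+H(L_i(r)-L_{i-1}(r))\big]\Big).
\]
Terms involving $L_0$ or $L_{m+1}$ are omitted.
\end{definition}

\begin{theorem}\label{LE}
On the event in Theorem \ref{Main}, for every $m$ and $H$ as above and every $H$-Gibbsian line ensemble, the top curve $L_1$ is generic with probability zero.
\end{theorem}

In other words, finitely many mutually repelling curves cannot hold each other in place, unless the top one eventually becomes a straight line in the past or in the future.

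\subsection*{Outline}
Section \ref{S2} collects the deterministic tools: the monotone coupling, the cross ratio estimates and the structure of local limits. In Section \ref{S3} we bound two local quantities on average, and we deduce Theorem \ref{Main} from three key lemmas. Those lemmas are proved in Section \ref{S4}. Section \ref{S5} contains the proofs of Theorems \ref{Det} and \ref{LE}.

\section{Polymer measures and monotonicity}\label{S2}

In this section $\omega$ is an arbitrary fixed environment.

\subsection{Grand monotone coupling}\label{S2.1}

Fix $s<t$ and put $N=t-s$. We write $Z(x,y)=Z(s,x;t,y)$ and $Q_{x,y}=Q^{s,t}_{x,y}$, and we call $x$ the \emph{source} and $y$ the \emph{sink}. The pair $(x,y)$ is \emph{admissible} if $0\le y-x\le N$. In that case we set
\[
\kappa(x,y)=\min(y-x,\ N-y+x).
\]
This is the number of steps of the rarer type. If $\kappa(x,y)=0$, then $Q_{x,y}$ is a point mass.

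For a vertex $v$ let $f_x(v)=Z(s,x;v)$ and $g_y(v)=Z(v;t,y)$. The probability of visiting $v$ is $Q_{x,y}(v)=f_x(v)g_y(v)/Z(x,y)$. The polymer is a Markov chain in both time directions. Given a visit to $v=(r,z)$, the next step is diagonal with probability $p_y(v)$ and the previous step was flat with probability $b_x(v)$, where
\[
p_y(v)=e^{\omega(r,z,1)}\,\frac{g_y(r+1,z+1)}{g_y(r,z)},\qquad
b_x(v)=e^{\omega(r-1,z,0)}\,\frac{f_x(r-1,z)}{f_x(r,z)}.
\]
These are defined whenever the denominators are positive. Note that $p_y$ does not depend on the source and $b_x$ does not depend on the sink.

\begin{lemma}\label{TP}
Let $r\in\lb s,t\rb$ and $A\subset\Z$. Let $Z^A(x,y)$ be the total weight of the paths from $(s,x)$ to $(t,y)$ with $\gamma(r)\in A$. If $x\le x'$ and $y\le y'$, then
\[
Z^A(x,y)\,Z^A(x',y')\ge Z^A(x,y')\,Z^A(x',y).
\]
\end{lemma}

\begin{proof}
We use the switching argument of \cite{KM}. A path from $x$ to $y'$ and a path from $x'$ to $y$ must meet, because their difference changes by at most one in each step. Exchange them after their first meeting. This gives a path from $x$ to $y$ and a path from $x'$ to $y'$. The operation is injective, and it preserves the product of the weights and the unordered pair of positions at time $r$.
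\end{proof}

Applying the lemma with $A=\Z$ on shorter time intervals gives the following. Among the sources that can reach $(r,z)$, and among the sinks that can be reached from $(r,z)$,
\begin{equation}\label{Ratio}
\frac{f_x(r,z')}{f_x(r,z)}\ \text{ and }\ \frac{g_y(r,z')}{g_y(r,z)}\ \text{ are }
\begin{cases}\text{nondecreasing in $x$ and $y$}&\text{if } z'>z,\\ \text{nonincreasing in $x$ and $y$}&\text{if } z'<z.\end{cases}
\end{equation}
In the same way, $b_x(v)$ is nondecreasing in $x$ and $p_y(v)$ is nondecreasing in $y$.

The next statement is the lattice version of \cite[Lemma 2.10]{BCD}.

\begin{lemma}\label{Coupling}
There are maps $\Gamma_{x,y}$ from $(0,1)^N$ to paths on $\lb s,t\rb$, indexed by all admissible pairs, such that:
\begin{enumerate}[label=\rm(\roman*)]
\item if $U$ is uniformly distributed, then $\Gamma_{x,y}(U)$ has law $Q_{x,y}$;
\item $\Gamma_{x,y}(U)$ is pointwise nondecreasing in $x$, $y$ and $U$ jointly.
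\end{enumerate}
Consequently $Q_{x,y}$ is stochastically increasing in $(x,y)$, and any two nondecreasing functions of the path are nonnegatively correlated under $Q_{x,y}$.
\end{lemma}

\begin{proof}
Set $\gamma(s)=x$ and $\gamma(r+1)=\gamma(r)+\mathbf 1\{U_r>1-p_y(r,\gamma(r))\}$ for $s\le r<t$. This gives (i). Let $\gamma'$ be built from $x'\ge x$, $y'\ge y$ and $U'\ge U$. If $\gamma(r)<\gamma'(r)$, then $\gamma(r+1)\le\gamma'(r+1)$ because steps lie in $\{0,1\}$. If $\gamma(r)=\gamma'(r)$, the same follows from $p_y\le p_{y'}$. This proves (ii). The last assertion is Harris's inequality for the independent variables $U_r$.
\end{proof}

We also need to know that a polymer squeezed between two others visits the vertices that they both visit.

\begin{lemma}\label{Sandwich}
Suppose $x\le x''\le x'$ and $y\le y''\le y'$, and that $Q_{x,y}(v)$ and $Q_{x',y'}(v)$ are positive. Then $(x'',y'')$ is admissible and
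\[
\frac1{Q_{x'',y''}(v)}\le\frac1{Q_{x,y}(v)}+\frac1{Q_{x',y'}(v)}.
\]
\end{lemma}

\begin{proof}
The sources that reach $v=(r,z)$ form an interval, and so do the sinks reached from $v$. Hence $Q_{x'',y''}(v)>0$, and
\[
\frac1{Q_{x'',y''}(v)}=\sum_{z'}\frac{f_{x''}(r,z')}{f_{x''}(v)}\cdot\frac{g_{y''}(r,z')}{g_{y''}(v)}.
\]
By \eqref{Ratio}, the terms with $z'\le z$ are at most the corresponding terms for $(x,y)$. The remaining terms are at most those for $(x',y')$.
\end{proof}

\subsection{Cross ratios}\label{S2.2}

Suppose $x\le x'$ and $y\le y'$, and that all four resulting pairs are admissible. Define
\[
\chi(x,x';y,y')=\log\frac{Z(x,y)\,Z(x',y')}{Z(x,y')\,Z(x',y)},
\]
which is nonnegative by Lemma \ref{TP}. When $\kappa(x,y)\ge1$ we abbreviate $\chi(x,y)=\chi(x,x+1;y,y+1)$; all four pairs are admissible in this case. By telescoping, $\chi(x,x';y,y')$ is the sum of $\chi(\cdot,\cdot)$ over $\lb x,x'-1\rb\times\lb y,y'-1\rb$.

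For the rest of this subsection fix $r\in\lb s,t\rb$ and $M\in\Z$, and let
\[
q(x,y)=Q_{x,y}(\gamma(r)>M).
\]
By Lemma \ref{Coupling} this is nondecreasing in $(x,y)$. The next lemma says that if $q$ responds to both endpoints, then the cross ratio is large.

\begin{lemma}\label{Base}
Let $a=q(x,y)$, $a_1=q(x',y)$ and $a_2=q(x,y')$, and suppose $0<a<1$. Then
\begin{equation}\label{Base1}
e^{\chi(x,x';y,y')}\ge1+\frac{(a_1-a)(a_2-a)}{a(1-a)}.
\end{equation}
In particular,
\begin{equation}\label{Base2}
\chi(x,x';y,y')\ge(a_2-a)\log(a_1/a)\ge(a_2-a)(a_1-a).
\end{equation}
\end{lemma}

\begin{proof}
Write $Z=Z^++Z^-$ according to whether $\gamma(r)>M$ or not. Lemma \ref{TP} gives
\[
Z^\pm(x',y')\ge \frac{Z^\pm(x',y)\,Z^\pm(x,y')}{Z^\pm(x,y)}.
\]
Adding the two inequalities and dividing by $Z(x',y)Z(x,y')/Z(x,y)$, we get
\[
e^{\chi(x,x';y,y')}\ge\frac{a_1a_2}{a}+\frac{(1-a_1)(1-a_2)}{1-a},
\]
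and the right side equals that of \eqref{Base1}. It is at least $1+(a_2-a)(a_1/a-1)$, which is at least $(a_1/a)^{a_2-a}$ by Bernoulli's inequality. Finally, $\log(a_1/a)\ge a_1-a$ because $a_1\le1$.
\end{proof}

\begin{lemma}\label{Sweep}
Let $(x_0,y_0)$ be admissible with $q(x_0,y_0)>0$. Let $x_1\ge x_0$ be such that $(x_1,y_0)$ is admissible, or let $x_1=\infty$ and put $q(\infty,y_0)=1$. Define
\[
G=\{(x,y)\text{ admissible}:\ x_0\le x<x_1,\ y\ge y_0,\ q(x,y)\le1/2\}.
\]
Then $\kappa\ge1$ on $G$, and
\begin{equation}\label{SweepEq}
\sum_{(x,y)\in G}\chi(x,y)\ge\frac14\log\frac{\min\big(1/4,\ q(x_1,y_0)\big)}{q(x_0,y_0)}.
\end{equation}
The same statement holds with the roles of sources and sinks exchanged.
\end{lemma}

\begin{remark}
Lemma \ref{Sweep} measures the cost of pulling a polymer above the level $M$. The cost is large if the polymer is initially unlikely to be there. It is paid entirely by polymers that still have probability at least $1/2$ of being at or below $M$.
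\end{remark}

\begin{proof}
On $G$ we have $0<q<1$, so $Q_{x,y}$ is not a point mass and $\kappa(x,y)\ge1$. In particular, if $(x,y)\in G$, then $(x+1,y)$ and $(x,y+1)$ are admissible. Each source is admissible with only finitely many sinks, and vice versa. Hence the following two searches end at admissible pairs.

Let $x_*$ be the first $x\ge x_0$ such that $x=x_1$ or $q(x,y_0)>1/4$. For $x_0\le x<x_*$, let $y_*(x)$ be the first $y\ge y_0$ with $q(x,y)>1/2$. Then $(x,y)\in G$ for $y_0\le y<y_*(x)$. Also $q(x,y_*(x))-q(x,y_0)\ge1/4$, so \eqref{Base2} yields
\[
\sum_{y=y_0}^{y_*(x)-1}\chi(x,y)=\chi(x,x+1;y_0,y_*(x))\ge\frac14\log\frac{q(x+1,y_0)}{q(x,y_0)}.
\]
Summing over $x_0\le x<x_*$ gives \eqref{SweepEq}. The last assertion follows because \eqref{Base1} is symmetric in $a_1$ and $a_2$.
\end{proof}

\subsection{Gibbs measures and local limits}\label{S2.3}

Fix sequences $s_n\downarrow-\infty$ and $t_n\uparrow\infty$, and write $Q^n_{x,y}=Q^{s_n,t_n}_{x,y}$. The objects $f_x$, $g_y$, $b_x$, $p_y$, $\kappa$ and $\chi$ then depend on $n$, which we do not display.

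We say that $Q^n_{x_n,y_n}$ \emph{converges locally} to a measure $\nu$ on bi-infinite paths if $Q^n_{x_n,y_n}(\eta)\to\nu(\eta)$ for every finite path $\eta$. The paths through a given vertex form a compact space, so every sequence has a locally convergent subsequence. The limit has mass at most one, and if it is nonzero it is a multiple of a Gibbs measure. If the limit has mass one, then the law of $\gamma(r)$ converges in total variation for each $r$.

A Gibbs measure is \emph{extremal} if it is an extreme point of the convex set of Gibbs measures. We use the following standard facts \cite[Chapter 7]{Georgii}.

\begin{enumerate}[label=(E\arabic*)]
\item\label{E1} If $\nu$ is a Gibbs measure, then for $\nu$-almost every $\gamma$ the measures $Q^n_{\gamma(s_n),\gamma(t_n)}$ converge locally to an extremal Gibbs measure $\nu^\gamma$, and $\nu=\int\nu^\gamma\,\nu(d\gamma)$. If $\nu$ is extremal, then $\nu^\gamma=\nu$ almost surely.
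\item\label{E2} If $\nu$ is extremal, then every event that is unaffected by changing finitely many values of $\gamma$ has probability $0$ or $1$. Any Gibbs measure bounded by a multiple of $\nu$ equals $\nu$.
\end{enumerate}

For a generic path we have
\begin{equation}\label{Gen}
\gamma(r)\to\pm\infty\quad\text{and}\quad r-\gamma(r)\to\pm\infty\qquad\text{as } r\to\pm\infty .
\end{equation}

\begin{lemma}\label{Pairs}
Suppose that along an infinite set of indices $Q^n_{x_n,y_n}$ converges locally to a nonzero measure $\nu$ carried by generic paths. Then $\nu$ charges every finite path, and the limits
\[
f(v)=\lim_n\frac{f_{x_n}(v)}{f_{x_n}(0,0)},\qquad g(v)=\lim_n\frac{g_{y_n}(v)}{g_{y_n}(0,0)}
\]
exist in $(0,\infty)$ and satisfy \eqref{Heat}. Moreover $\langle f,g\rangle<\infty$, and $\nu$ is a multiple of the measure $\nu_{f,g}$ in \eqref{nufg}. Finally, $y_n\to\infty$ and $t_n-y_n\to\infty$.
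\end{lemma}

\begin{proof}
Let $\eta$ be a finite path and $\gamma$ a generic one. By \eqref{Gen}, $\eta$ extends to a path from $(s,\gamma(s))$ to $(t,\gamma(t))$ once $-s$ and $t$ are large. The Gibbs property then gives $\nu(\eta)>0$.

It follows that $b_{x_n}(v)$ and $p_{y_n}(v)$ converge to limits in $(0,1)$, namely the transition probabilities of $\nu$. These numbers determine the ratios of $f_{x_n}$ and of $g_{y_n}$ across every edge. Hence $f$ and $g$ exist and are positive. The sums in \eqref{Heat} are finite, so those equations pass to the limit. For a path $\eta$ on $\lb s,t\rb$ we obtain
\[
\nu(\eta)=\nu(\gamma(0)=0)\,f(s,\eta(s))\,w(\eta)\,g(t,\eta(t)).
\]
This identifies $\nu$ and shows that $\langle f,g\rangle<\infty$. Lastly, every fixed vertex $(r,z)$ can reach $(t_n,y_n)$ for large $n$. This means that $y_n\ge z$ and $t_n-y_n\ge r-z$.
\end{proof}

We call $(f,g)$ the \emph{limit pair} of $(x_n,y_n)$ along the given indices. It is determined by $\nu_{f,g}$, through the transition probabilities. By \ref{E1}, every extremal Gibbs measure carried by generic paths equals $\nu_{f,g}$ for a limit pair along the full sequence, with no loss of mass.

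Write $f\preceq f'$ if $z\mapsto f'(r,z)/f(r,z)$ is nondecreasing for every $r$. Write $f\prec f'$ if in addition $f\ne f'$. We use the same notation for $g$.

\begin{lemma}\label{Order}
Let $(f,g)$ and $(f',g')$ be the limit pairs of $(x_n,y_n)$ and $(x_n',y_n')$ along the same indices.
\begin{enumerate}[label=\rm(\roman*)]
\item If $x_n\le x_n'$ for infinitely many $n$, then $f\preceq f'$. In particular $f$ and $f'$ are always comparable.
\item If $f\prec f'$, then $f(0,1)<f'(0,1)$, and $x_n<x_n'$ for all large $n$.
\item If $f\prec f'$, $g=g'$ and $\nu_{f,g}$ is extremal, then $f'(0,z)/f(0,z)\to\infty$ as $z\to\infty$.
\end{enumerate}
The same statements hold with the roles of sources and sinks exchanged.
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{Ratio}. For the other parts let $\rho=f'/f$, so that $\rho(0,0)=1$. By \eqref{Heat}, $\rho(r+1,z)$ is a convex combination of $\rho(r,z-1)$ and $\rho(r,z)$ with strictly positive coefficients. Since $\rho$ is nondecreasing in $z$,
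\begin{equation}\label{Interlace}
\rho(r,z-1)\le\rho(r+1,z)\le\rho(r,z),
\end{equation}
and if one of these inequalities is an equality then so is the other.

Suppose $\rho(0,1)=1$. Backward induction on $r$, using \eqref{Interlace}, shows that $\rho=1$ on the cone $C=\{(r,z):r\le0,\ r\le z\le1\}$. By \eqref{Gen}, a generic path lies in $C$ at all sufficiently negative times. Thus, for any vertex $v$, the $\nu_{f,g}$-probability of visiting $v$ and lying in $C$ at time $r$ tends to the probability of visiting $v$ as $r\to-\infty$. By \eqref{nufg} this says
\[
f(v)=\lim_{r\to-\infty}\ \sum_{z:\,(r,z)\in C}f(r,z)\,Z(r,z;v).
\]
The same formula holds for $f'$, so $f=f'$. This proves the first claim in (ii), and the second follows from (i).

For (iii), note that $\sup_z\rho(r,z)$ does not depend on $r$, by \eqref{Interlace}. If this supremum is finite, then $\nu_{f',g}$ is bounded by a multiple of $\nu_{f,g}$. By \ref{E2} the two measures agree, and so $f=f'$, a contradiction.

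The proofs for sinks are the same. There $(g'/g)(r,z)$ is a strict convex combination of the values at $(r+1,z)$ and $(r+1,z+1)$, and one uses the cone $\{r\ge0,\ 0\le z\le r+1\}$.
\end{proof}

\section{Absence of bi-infinite Gibbs measures}\label{S3}

Stationarity enters the proof of Theorem \ref{Main} only through Proposition \ref{Average} and the short Lemma \ref{Key1}. The rest of the argument concerns a fixed environment.

\subsection{Bounds on two local quantities}\label{S3.1}

Fix $s<t$ with $N=t-s$, and use the notation of Section \ref{S2.1}. Let $\pi$ be the probability measure on $\lb0,N\rb$ with $\pi(k)$ proportional to $(1+\min(k,N-k))^{-2}$. Since $2\sum_{j\ge1}j^{-2}<4$, we have
\begin{equation}\label{pi}
\pi(y-x)\ge\tfrac14\,(1+\kappa(x,y))^{-2}\qquad\text{for admissible }(x,y).
\end{equation}
For a sink $y$ define the mixture $\bar Q_y=\sum_x\pi(y-x)Q_{x,y}$. Under $\bar Q_y$ the probability of a path is its weight times a function of its starting point. Therefore the path is a Markov chain when read backward from $(t,y)$. Let $\bar b_y(v)$ be the probability under $\bar Q_y$ that the step into $v$ is flat, given a visit to $v$. One should think of $\bar b_y(v)$ as a prediction of $b_x(v)$ made without knowing $x$.

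\begin{definition}\label{DefTI}
For $v=(r,z)$ with $s<r<t$ define
\begin{align*}
\sT^{s,t}(v)&=\sum_{x,y}\chi(x,y)\,Q_{x,y}(\gamma\text{ turns at }v),\\
\sI^{s,t}(v)&=\sum_{x,y}\chi(x,y)\sqrt{\kappa(x,y)}\sum_{x'\in\{x,x+1\}}Q_{x',y}(v)\,\big(b_{x'}(v)-\bar b_y(v)\big)^2 .
\end{align*}
The sums run over admissible pairs with $\kappa(x,y)\ge1$, and terms with $Q_{x',y}(v)=0$ are zero. For all other $v$ both quantities are zero.

An environment is \emph{tame} if there are $s_n\downarrow-\infty$ and $t_n\uparrow\infty$ such that $\sT_n=\sT^{s_n,t_n}$ and $\sI_n=\sI^{s_n,t_n}$ satisfy
\[
\sup_n\big(\sT_n(v)+\sI_n(v)\big)<\infty\qquad\text{for every vertex }v.
\]
\end{definition}

\begin{proposition}\label{Average}
If $\omega$ is stationary with finite free energy, then it is almost surely tame.
\end{proposition}

\begin{proof}
We first bound the total contribution of one pair $(x,y)$, then sum over pairs, and finally position the time interval.

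\step{1} Let $\Phi(x,y;v)$ be the contribution of $(x,y)$ to $\sT^{s,t}(v)+\sI^{s,t}(v)$. In this step we show that
\begin{equation}\label{OnePair}
\sum_v\Phi(x,y;v)\le6\,\kappa(x,y)\,\chi(x,y).
\end{equation}
Write $\kappa=\kappa(x,y)\ge1$. Every turn is adjacent to a step of the rarer type, so a path from $x$ to $y$ has at most $2\kappa$ turns. The terms of $\sT^{s,t}$ thus contribute at most $2\kappa\chi(x,y)$.

Next let $x'\in\{x,x+1\}$. On paths that start from $x'$ we have $\bar Q_y=\pi(y-x')Q_{x',y}$. Hence the relative entropy of $Q_{x',y}$ with respect to $\bar Q_y$ equals $-\log\pi(y-x')$. By \eqref{pi} and $\kappa(x',y)\le\kappa+1$, this is at most $2\log(4+2\kappa)$.

Both measures are backward Markov chains started from $(t,y)$. By the chain rule, the same relative entropy is the sum over $v$ of $Q_{x',y}(v)$ times the relative entropy between Bernoulli laws with parameters $b_{x'}(v)$ and $\bar b_y(v)$. Pinsker's inequality now gives
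\[
\sum_vQ_{x',y}(v)\big(b_{x'}(v)-\bar b_y(v)\big)^2\le\log(4+2\kappa)\le2\sqrt\kappa .
\]
So the terms of $\sI^{s,t}$ contribute at most $4\kappa\chi(x,y)$, and \eqref{OnePair} follows.

\step{2} Put $F(k)=\E[\log Z(0,0;N,k)]$. Bounding $Z$ from below by the weight of one path, and enlarging $K$ if necessary, we have $|F(k)|\le KN$. By stationarity,
\[
\E[\chi(x,x+k)]=2F(k)-F(k-1)-F(k+1).
\]
Summation by parts gives
\begin{equation}\label{Telescope}
\sum_{k=1}^{N-1}\min(k,N-k)\,\E[\chi(0,k)]=F(\lfloor N/2\rfloor)+F(\lceil N/2\rceil)-F(0)-F(N)\le4KN.
\end{equation}
Let $e_N(j)$ be the expectation of $\sT^{s,t}(v)+\sI^{s,t}(v)$ at $v=(s+j,z)$. It depends on neither $s$ nor $z$. Translating each term by $-x$ in space, and then using \eqref{OnePair} and \eqref{Telescope}, we find
\begin{equation}\label{SumJ}
\sum_{j\in\Z}e_N(j)=\sum_{k=1}^{N-1}\sum_{j,x}\E\big[\Phi(x,x+k;(s+j,0))\big]=\sum_{k=1}^{N-1}\E\Big[\sum_v\Phi(0,k;v)\Big]\le24KN.
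\end{equation}

\step{3} For an integer $a$ define
\[
W_{N,a}=\sum_{(r,z)\in\Z^2}2^{-|r|-|z|}\big(\sT^{-a,N-a}(r,z)+\sI^{-a,N-a}(r,z)\big).
\]
Then $\E[W_{N,a}]=\sum_{r,z}2^{-|r|-|z|}e_N(r+a)$, so \eqref{SumJ} gives $\sum_a\E[W_{N,a}]\le216KN$. For $N\ge12$ the interval $[N/3,2N/3]$ contains at least $N/4$ integers. One of them, say $a_N$, satisfies $\E[W_{N,a_N}]\le864K$. By Fatou's lemma, $\liminf_NW_{N,a_N}<\infty$ almost surely. On this event a subsequence of the intervals $\lb-a_N,N-a_N\rb$ shows that $\omega$ is tame.
\end{proof}

\subsection{Proof of Theorem \ref{Main}}\label{S3.2}

We state three key lemmas, which are proved in Section \ref{S4}. They treat the possible behaviors of the two ends of a path. Note that $\gamma(r)-r$ is nonincreasing, and that it is constant exactly on the diagonal stretches of $\gamma$.

The first lemma concerns paths whose two ends lie on different diagonals.

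\begin{lemma}\label{Key1}
Let $\omega$ be stationary. Almost surely, no Gibbs measure charges the set of paths for which the limits of $\gamma(r)-r$ as $r\to-\infty$ and as $r\to\infty$ are finite and different.
\end{lemma}

The second concerns paths that are diagonal in the far future only.

\begin{lemma}\label{Key2}
Let $\omega$ be tame. There is no extremal Gibbs measure under which, almost surely, $\gamma(r)-r$ has a finite limit as $r\to\infty$ and tends to $\infty$ as $r\to-\infty$.
\end{lemma}

The third is the main case.

\begin{lemma}\label{Key3}
Let $\omega$ be tame, and suppose that every Gibbs measure is carried by paths that are straight or generic. Then no extremal Gibbs measure is carried by generic paths.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{Main}]
The maps $(r,z)\mapsto(r,r-z)$ and $(r,z)\mapsto(-r,-z)$ act on paths and on environments. The first exchanges flat and diagonal steps, and the second exchanges past and future. Both preserve the conditions in Definition \ref{Ass}, and both map Gibbs measures to Gibbs measures. By Proposition \ref{Average}, there is an event of probability one on which all four images of $\omega$ are tame and satisfy the conclusion of Lemma \ref{Key1}. Fix $\omega$ in this event.

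Let $\nu$ be extremal. By \ref{E2}, each end of the path is almost surely eventually flat, almost surely eventually diagonal, or almost surely has infinitely many turns. Suppose that $\nu$ is not carried by generic paths. After applying one of the symmetries, we may assume that $\gamma(r)-r$ has a finite limit as $r\to\infty$. Its limit as $r\to-\infty$ is almost surely constant. That limit is not infinite by Lemma \ref{Key2}, so by Lemma \ref{Key1} the two limits agree. Hence $\nu$ is carried by a straight path.

By \ref{E1}, every Gibbs measure is therefore carried by paths that are straight or generic. Lemma \ref{Key3} now shows that every extremal Gibbs measure is carried by a straight path. One more application of \ref{E1} finishes the proof.
\end{proof}

\section{Proof of the three key lemmas}\label{S4}

\subsection{Proof of Lemma \ref{Key1}}

Fix integers $c<c'$. Let $\mathcal X$ be the countable set of paths with $\gamma(r)-r=c'$ for all sufficiently negative $r$ and $\gamma(r)-r=c$ for all sufficiently large $r$. Any two paths in $\mathcal X$ agree outside a finite interval, so the ratio of their weights is well defined. A Gibbs measure assigns them masses in this ratio. It can therefore charge $\mathcal X$ only on the event $A$ that these relative weights are summable.

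On $A$, normalize the weights to a probability measure on $\mathcal X$, and let $P_j$ be the probability that the first flat step begins at time $j$. Off $A$ put $P_j=0$. Translation by $(1,1)$ preserves $\mathcal X$ and $A$, so $\E[P_j]$ does not depend on $j$. Since $\sum_jP_j=\mathbf 1_A$, we get $\E[P_j]=0$ and $\P(A)=0$. A union over $c<c'$ completes the proof.\qed

\subsection{Proof of Lemma \ref{Key2}}

From now on $\omega$ is tame, and $s_n,t_n$ are as in Definition \ref{DefTI}. We begin with a criterion which is also used in Section \ref{S4.3}. It says that a tame environment cannot contain a long range of sources that all visit $v$, disagree about how to arrive there, and carry a positive amount of $\chi$.

\begin{lemma}\label{Criterion}
Fix a vertex $v$ and $c>0$. Suppose that, for $n$ in an infinite set, we are given sources $x_n<x_n'$, a finite set $Y_n$ of sinks, and numbers $\beta_n(y)\ge0$ with $\sum_{y\in Y_n}\beta_n(y)\ge c$, such that:
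\begin{enumerate}[label=\rm(\alph*)]
\item $Q^n_{x,y}(v)\ge c$ for $x_n\le x\le x_n'$ and $y\in Y_n$;
\item $b_{x_n'}(v)-b_{x_n}(v)\ge c$;
\item $\chi(x,y)\ge c\,\beta_n(y)\,(b_{x+1}(v)-b_x(v))$ for $x_n\le x<x_n'$ and $y\in Y_n$;
\item the minimum $\kappa_n$ of $\kappa(x,y)$ over the pairs in {\rm(c)} tends to infinity.
\end{enumerate}
Then $\sI_n(v)\to\infty$ along this set of indices.
\end{lemma}

\begin{proof}
Abbreviate $b_x=b_x(v)$. For any $\bar b\in\R$, the function $(u-\bar b)^2$ on $[b_x,b_{x+1}]$ is at most the sum of its values at the two endpoints. Hence
\[
\sum_{x=x_n}^{x_n'-1}(b_{x+1}-b_x)\big[(b_x-\bar b)^2+(b_{x+1}-\bar b)^2\big]\ge\int_{b_{x_n}}^{b_{x_n'}}(u-\bar b)^2\,du\ge\frac{c^3}{12}.
\]
Take $\bar b=\bar b_y(v)$, which does not depend on $x$, and sum over $y\in Y_n$. With (a) and (c) this gives $\sI_n(v)\ge c^6\sqrt{\kappa_n}/12$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Key2}]
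Suppose that $\nu$ is such a measure. The limit of $\gamma(r)-r$ as $r\to\infty$ is constant by \ref{E2}. After translating the environment in space we may assume that it is $0$. By \ref{E1} there are sources $x_n$ with $x_n-s_n\to\infty$ such that $Q^n_{x_n,t_n}$ converges locally to $\nu$. We abbreviate $Q_x=Q^n_{x,t_n}$.

Under $\nu$ and under every $Q_x$ we have $\gamma(r)\ge r$ for all $r$. Let $\tau=\min\{r:\gamma(r)=r\}$, which is finite $\nu$-almost surely. For $s_n<j<t_n$ we have $\{\tau\le j\}=\{\gamma(j)=j\}$, and on $\{\tau=j\}$ the path turns at $(j,j)$. Moreover,
\[
b_x(j,j)=Q_x(\tau=j\mid\tau\le j).
\]
Fix $j_0$ with $\nu(\tau=j_0)>0$. Note that $\nu(\tau>r)>0$ for every $r$, because the Gibbs property allows a flat step to be postponed past any given time.

\step{1} In this step we show the following. If $r>j_0$, and if $x_n'\ge x_n$ satisfy $Q_{x_n'}(\tau\le r)\ge1/2$, then
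\begin{equation}\label{Hazard}
\liminf_n\ Q_{x_n'}(\tau=j_0)\ge\tfrac12\,\nu(\tau=j_0).
\end{equation}
Let $h_j=\nu(\tau=j\mid\tau\le j)$ for $j\ge j_0$. Then $h_j<1$ for $j>j_0$, and $b_{x_n}(j,j)\to h_j$. We prove by downward induction on $j\in\lb j_0,r\rb$ that $b_{x_n'}(j,j)\to h_j$ as well.

Assume this for the indices in $\lb j+1,r\rb$, and let $v=(j,j)$. Then
\[
Q_{x_n'}(v)=Q_{x_n'}(\tau\le r)\prod_{i=j+1}^{r}\big(1-b_{x_n'}(i,i)\big)
\]
is at least some $c>0$ for large $n$. By Lemma \ref{Coupling}, $Q_x(v)=Q_x(\gamma(j)\le j)$ is nonincreasing in $x$. So $Q_x(v)\ge c$ for all $x\in\lb x_n,x_n'\rb$. Such $x$ satisfy $x\le j$, and therefore $\kappa(x,t_n)\ge\min(t_n-j,\ x_n-s_n)\to\infty$.

Let $a_x=Q_x(\gamma(j-1)>j-1)$. For large $n$ we have $a_x\ge a_{x_n}>0$. The same event has probability one under $Q^n_{x,t_n+1}$. If $a_x<1$, then \eqref{Base1} with $a_2=1$ gives $e^{\chi(x,t_n)}\ge a_{x+1}/a_x$. Thus $\chi(x,t_n)\ge a_{x+1}-a_x$, an inequality which is trivial if $a_x=1$. Since $1-a_x=(1-b_x(v))Q_x(v)$ and $Q_x(v)\ge Q_{x+1}(v)$, we conclude that
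\[
\chi(x,t_n)\ge a_{x+1}-a_x\ge c\,\big(b_{x+1}(v)-b_x(v)\big)\qquad\text{for }x_n\le x<x_n'.
\]
If the nonnegative difference $b_{x_n'}(v)-b_{x_n}(v)$ did not tend to zero, then Lemma \ref{Criterion} with $Y_n=\{t_n\}$ and $\beta_n=1$ would contradict tameness. This completes the induction.

It follows that $Q_{x_n'}(\tau=j_0\mid\tau\le r)\to\nu(\tau=j_0\mid\tau\le r)$, which implies \eqref{Hazard}.

\step{2} Fix $r>j_0$ with $\nu(\tau>r)<1/4$. Apply Lemma \ref{Sweep} to the event $\{\gamma(r)>r\}$, with $(x_0,y_0)=(x_n,t_n)$ and $x_1=\infty$. This event has probability one for every sink $y>t_n$. Hence the set $G$ consists of pairs $(x,t_n)$ with $x\ge x_n$ and $Q_x(\tau\le r)\ge1/2$. Apply Step 1 to the source that minimizes $Q_x(\tau=j_0)$ over $G$. Together with \eqref{SweepEq} this gives
\[
\liminf_n\ \sT_n(j_0,j_0)\ge\frac{\nu(\tau=j_0)}{8}\,\log\frac1{4\,\nu(\tau>r)}.
\]
The right side tends to infinity as $r\to\infty$, which contradicts tameness.
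\end{proof}

\subsection{Proof of Lemma \ref{Key3}}\label{S4.3}

Suppose that some extremal Gibbs measure is carried by generic paths. We split the proof into four steps. Step 1 shows that two limit pairs cannot be strictly ordered in both coordinates. Step 2 uses this to select an extremal measure with very few limit pairs above it. Step 3 shows that the polymers produced by Lemma \ref{Sweep} then turn at the origin with a probability that does not depend on the level $M$. Step 4 sends $M$ to infinity.

\step{1} We claim that there are no limit pairs $(f,g)$ and $(f',g')$, along a common set of indices, with $f\prec f'$ and $g\prec g'$.

Suppose there are, and let them come from $(x_n,y_n)$ and $(x_n',y_n')$. By Lemma \ref{Order}(ii), $x_n<x_n'$ and $y_n<y_n'$ for large $n$. Let $D_n=\lb x_n,x_n'\rb\times\lb y_n,y_n'\rb$. Both limit measures charge every vertex. So Lemma \ref{Sandwich} provides $c>0$ such that, for large $n$,
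\begin{equation}\label{Visit}
Q^n_{x,y}(u)\ge c\qquad\text{for all }(x,y)\in D_n\text{ and }u\in\{(0,0),(0,1),(1,1)\}.
\end{equation}
Since $x$ reaches the origin, $s_n\le x\le0$. Therefore $\kappa\ge\min(y_n,\ t_n-y_n')$ on $D_n$, and this tends to infinity by Lemma \ref{Pairs}.

Let $q(x,y)=Q^n_{x,y}(\gamma(0)>0)$, which lies in $[c,1-c]$ on $D_n$ by \eqref{Visit}. Put
\[
R_x=\frac{f_x(0,1)}{f_x(0,0)},\qquad S_y=\frac{g_y(0,1)}{g_y(0,0)}.
\]
Then
\[
\frac{q(x,y)}{1-q(x,y)}=R_xS_y\cdot\frac{\displaystyle\sum_{z\ge1}\frac{f_x(0,z)}{f_x(0,1)}\,\frac{g_y(0,z)}{g_y(0,1)}}{\displaystyle\sum_{z\le0}\frac{f_x(0,z)}{f_x(0,0)}\,\frac{g_y(0,z)}{g_y(0,0)}},
\]
and by \eqref{Ratio} the last fraction is nondecreasing in $x$ and in $y$. Write $\logit u=\log(u/(1-u))$. The derivative of this function is at least $4$ on $(0,1)$ and at most $c^{-2}$ on $[c,1-c]$. For $v=(1,1)$, the difference $\logit b_x(v)-\log R_x$ does not depend on $x$. Consequently, for $x_n\le x<x_n'$ and $y_n\le y<y_n'$,
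\begin{align*}
q(x+1,y)-q(x,y)&\ge c^2\log(R_{x+1}/R_x)\ge4c^2\big(b_{x+1}(v)-b_x(v)\big),\\
q(x,y+1)-q(x,y)&\ge c^2\beta_n(y),\qquad\text{where }\beta_n(y)=\log(S_{y+1}/S_y)\ge0.
\end{align*}
By \eqref{Base2} we obtain $\chi(x,y)\ge4c^4\beta_n(y)(b_{x+1}(v)-b_x(v))$.

Take $Y_n=\lb y_n,y_n'-1\rb$. The sum of $\beta_n$ over $Y_n$ converges to $\log(g'(0,1)/g(0,1))$, which is positive by Lemma \ref{Order}(ii). Likewise $b_{x_n'}(v)-b_{x_n}(v)$ has a positive limit, because $f'(0,1)>f(0,1)$. Lemma \ref{Criterion} now contradicts tameness, and the claim is proved.

\step{2} Let $\nu=\nu_{f,g}$ be an extremal Gibbs measure carried by generic paths. Fix $(x_n,y_n)$ such that $Q^n_{x_n,y_n}$ converges locally to $\nu$.

Suppose that $x_n'\ge x_n$ and $y_n'\ge y_n$, and that $Q^n_{x_n',y_n'}$ converges locally along a subsequence to a nonzero measure $\nu'$. By Lemma \ref{Coupling},
\[
\nu'(\gamma(r)\le z)\le\nu(\gamma(r)\le z)\qquad\text{for all }(r,z).
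\]
Taking $z$ fixed and $r\to\infty$, and using \eqref{Gen}, we see that $\nu'$ charges no flat straight path. Taking $z-r$ fixed and $r\to-\infty$, we see that it charges no diagonal straight path. By the hypothesis of the lemma, $\nu'$ is carried by generic paths. It therefore has a limit pair $(f',g')$, with $f\preceq f'$ and $g\preceq g'$. We say that such a pair lies \emph{above} $\nu$.

In this step we show that $\nu$ can be chosen so that at least one of the following holds:
\begin{equation}\label{Choice}
\text{all pairs above $\nu$ have }g'=g;\qquad\text{or}\qquad\text{all pairs above $\nu$ have }f'=f.
\end{equation}

Start from any extremal measure $\nu_0=\nu_{f_0,g_0}$ carried by generic paths. If every pair above $\nu_0$ equals $(f_0,g_0)$, take $\nu=\nu_0$. Otherwise, by Step 1, some pair above $\nu_0$ differs from $(f_0,g_0)$ in exactly one coordinate. Suppose it is $(f',g_0)$ with $f'\ne f_0$, and put $\nu'=\nu_{f',g_0}$.

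Let $A$ be the set of paths $\gamma$ such that
\[
\frac{Z(v;t_n,\gamma(t_n))}{Z(0,0;t_n,\gamma(t_n))}\longrightarrow g_0(v)\qquad\text{for every vertex }v.
\]
By \ref{E1} and Lemma \ref{Pairs}, $\nu_0(A)=1$. The event $A$ depends only on $(\gamma(r):r\ge0)$. Under $\nu_0$ and under $\nu'$ this process is a Markov chain with the same transition probabilities, and both initial laws charge every integer. Hence $\nu'(A)=1$.

By \ref{E1}, $\nu'$ is then a mixture of extremal measures, carried by generic paths, whose limit pairs have second coordinate $g_0$. Since $\nu'\ne\nu_0$, one of them is $\nu_{f_1,g_0}$ with $f_1\ne f_0$. By Lemma \ref{Order}(i) we may rename $f_0$ and $f_1$ as $f_-$ and $f$ in such a way that $f_-\prec f$. We take $g=g_0$ and $\nu=\nu_{f,g}$.

Any pair $(f'',g'')$ above $\nu$ satisfies $f_-\prec f''$ and $g\preceq g''$. The pair $(f_-,g)$ is a limit pair along the full sequence, so Step 1 forces $g''=g$. This is the first alternative in \eqref{Choice}. If instead the pair above $\nu_0$ is $(f_0,g')$ with $g'\ne g_0$, the same argument applied to the past of the path gives the second alternative.

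In the remaining steps we assume the first alternative. The second is handled in the same way with sources and sinks exchanged, since Lemmas \ref{Sweep} and \ref{Order} hold in both forms.

\step{3} We distinguish two cases.
\begin{itemize}
\item[(I)] Every pair above $\nu$ equals $(f,g)$. In this case put $f'=f$ and $x_n'=\infty$.
\item[(II)] Some pair above $\nu$ is $(f',g)$ with $f\prec f'$. In this case let $(x_n',y_n')\ge(x_n,y_n)$ be the sequence that produces it, and from now on restrict $n$ to the corresponding subsequence. By Lemma \ref{Sandwich}, $(x_n',y_n)$ is admissible for large $n$.
\end{itemize}
For $M\in\Z$ put $\epsilon_M=\nu(\gamma(0)>M)$. This is positive and tends to $0$ as $M\to\infty$. Fix $M$ with $\epsilon_M<1/4$, and let $q_n(x,y)=Q^n_{x,y}(\gamma(0)>M)$, so that $q_n(x_n,y_n)\to\epsilon_M$. Let $G_n$ be the set in Lemma \ref{Sweep} for this event, with $(x_0,y_0)=(x_n,y_n)$ and $x_1=x_n'$. In this step we prove that
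\begin{equation}\label{Turn}
\liminf_n\ \min_{(x,y)\in G_n}Q^n_{x,y}\big(\gamma\text{ turns at }(0,0)\big)\ge c_0
\end{equation}
for a constant $c_0>0$ which does not depend on $M$.

Choose minimizers $(x_n'',y_n'')\in G_n$. Pass to a subsequence along which the lower limit in \eqref{Turn} is attained and $Q^n_{x_n'',y_n''}$ converges locally to a measure $\nu''$. For every $L$, the definition of $G_n$ and Lemma \ref{Coupling} give
\[
Q^n_{x_n'',y_n''}(-L\le\gamma(0)\le M)\ge\tfrac12-Q^n_{x_n,y_n}(\gamma(0)<-L).
\]
Letting $n\to\infty$ and then $L\to\infty$ shows that $\nu''$ has mass at least $1/2$. Its limit pair lies above $\nu$, so it has the form $(f'',g)$. Moreover $f\preceq f''\preceq f'$. In case (I) this holds because $f''=f$, and in case (II) because $x_n\le x_n''<x_n'$.

Since $f(0,0)=f'(0,0)=f''(0,0)=1$, it follows that $f''(0,z)\le f(0,z)$ for $z\le0$ and $f''(0,z)\le f'(0,z)$ for $z\ge0$. Hence
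\[
\nu''(\gamma(0)=0)\ge\frac1{2\langle f'',g\rangle}\ge\frac1{2\big(\langle f,g\rangle+\langle f',g\rangle\big)}.
\]
Given a visit to the origin, the polymer arrives by a flat step and leaves by a diagonal one with probability
\[
b_{x_n''}(0,0)\,p_{y_n''}(0,0)\ge b_{x_n}(0,0)\,p_{y_n}(0,0).
\]
The right side converges to a positive number that depends only on $\nu$. This proves \eqref{Turn}.

\step{4} Combining \eqref{Turn} with \eqref{SweepEq}, we obtain
\begin{equation}\label{Final}
\liminf_n\ \sT_n(0,0)\ge\frac{c_0}4\,\log\frac{\min(1/4,\ \epsilon_M')}{\epsilon_M},\qquad\text{where }\epsilon_M'=\liminf_n\,q_n(x_n',y_n).
\end{equation}
In case (I) we have $\epsilon_M'=1$ by convention, so the right side of \eqref{Final} tends to infinity with $M$.

In case (II), Lemma \ref{Sandwich} gives $c_1>0$ with $Q^n_{x_n',y_n}(0,0)\ge c_1$ for large $n$. The normalized functions $f_{x_n'}$ and $g_{y_n}$ converge to $f'$ and $g$. Fatou's lemma and the monotonicity of $f'/f$ therefore give
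\[
\epsilon_M'\ge c_1\sum_{z>M}f'(0,z)\,g(0,z)\ge c_1\,\langle f,g\rangle\,\frac{f'(0,M)}{f(0,M)}\;\epsilon_M .
\]
By Lemma \ref{Order}(iii), $\epsilon_M'/\epsilon_M\to\infty$. So the right side of \eqref{Final} tends to infinity in this case too.

In both cases $\sT_n(0,0)$ is unbounded. This contradicts tameness and proves Lemma \ref{Key3}.\qed

\section{Deterministic environments and line ensembles}\label{S5}

\subsection{Proof of Theorem \ref{Det}}\label{S5.1}

The restriction of a polymer measure to a shorter time interval is a mixture of polymer measures. Hence $\Theta_n(v)$ is nonincreasing in $n$.

\medskip\noindent{\bf Proof of (i).} Suppose that $\Theta_n(v)\ge\epsilon>0$ for all $n$. A subsequential local limit of the maximizers in \eqref{Theta} gives mass at least $\epsilon$ to paths that turn at $v$. After normalization it is a Gibbs measure that is not carried by straight paths. On the event in Theorem \ref{Main} this is impossible.

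\medskip\noindent{\bf Proof of (ii).} Suppose the claim fails. Then there are $\epsilon>0$, integers $n_j\to\infty$, environments $\omega_j$ bounded by $B$, and squares $\Lambda_j$ of side at least $n_j$, such that the average of $\Theta_{n_j}$ over $\Lambda_j$ in the environment $\omega_j$ is at least $\epsilon$. Let $\P_j$ be the law of $\omega_j$ seen from a uniformly chosen vertex of $\Lambda_j$.

The environments bounded by $B$ form a compact space, so a subsequence of $\P_j$ converges weakly to some $\P$. This limit is translation invariant because the side lengths diverge. It has finite free energy because it is bounded.

For fixed $n$, the quantity $\Theta_n(0,0)$ is a maximum of finitely many continuous functions of the environment. By monotonicity in $n$, its expectation under $\P_j$ is at least $\epsilon$ once $n_j\ge n$. Hence $\E[\Theta_n(0,0)]\ge\epsilon$ for every $n$. This contradicts (i) and bounded convergence.

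\medskip\noindent{\bf Proof of (iii).} By monotonicity it suffices to treat even $n$. Use the coordinate $u=2z-r$, in which paths take steps $\pm1$. Let $M=4\lceil\log n\rceil$, and consider the following Markov chain. From a multiple of $M/2$ it moves by $\pm1$ with equal probabilities. From any other point it steps toward the nearest multiple of $M$ with probability $3/4$. Let $e^\omega$ be its transition probabilities. Then $|\omega|\le\log4$, and the polymer measures are the bridges of this chain.

Let $v$ be a vertex with $u\in M\Z$, and choose the source and sink in \eqref{Theta} with the same value of $u$ as $v$. By periodicity we may take this value to be $0$. Then $\Theta_n(v)$ is at least the probability of the following event for the chain started from $0$: it is at $1,0,1$ at the times $n-1,n,n+1$, and it is at $0$ at time $2n$.

First consider the chain with $M=\infty$, which always drifts toward $0$. It is positive recurrent with period two, so the probability of this event converges to some $c_2>0$ along even $n$. The two chains can be coupled until they reach $\pm M/2$. There are at most $n+1$ excursions from $0$, and each reaches $\pm M/2$ with probability $2/(3^{M/2}-1)=O(n^{-2})$. Thus $\Theta_n(v)\ge c_2/2$ for large even $n$. The vertices with $u\in M\Z$ have density $1/M$, and (iii) follows by taking very large squares.\qed

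\begin{remark}
In the environment with $M=\infty$, the chain run from time $-\infty$ in its periodic equilibrium is a Gibbs measure that charges paths with turns. So Theorem \ref{Main} fails for some bounded environments that are not stationary.
\end{remark}

\subsection{Proof of Theorem \ref{LE}}

Fix $\omega$ in the event of Theorem \ref{Main}, and let $\mathbf P$ be the law of an $H$-Gibbsian line ensemble. Suppose that $L_1$ is generic with positive probability. This event is unaffected by resampling on finite intervals. We may therefore condition on it and assume that $L_1$ is generic almost surely.

The idea is that a single polymer with the endpoints of $L_1$ is squeezed between the bottom and top curves. Define the mixture
\[
\nu_n=\mathbf E\big[Q^{-n,n}_{L_1(-n),L_1(n)}\big].
\]
The conditional density of $L_1$ with respect to its polymer measure is a nondecreasing function of $L_1$, because $H$ is nondecreasing. By the correlation inequality in Lemma \ref{Coupling},
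\begin{equation}\label{Top}
\nu_n(\gamma(r)\ge z)\le\mathbf P(L_1(r)\ge z)\qquad\text{for }|r|<n\text{ and }z\in\Z.
\end{equation}
In the same way, the conditional density of $L_m$ is a nonincreasing function of $L_m$. Since $L_m\le L_1$, both parts of the last assertion of Lemma \ref{Coupling} give
\[
\nu_n(\gamma(r)\le z)\le\mathbf E\big[Q^{-n,n}_{L_m(-n),L_m(n)}(\gamma(r)\le z)\big]\le\mathbf P(L_m(r)\le z).
\]
Thus $\gamma(0)$ is tight under $\nu_n$. A subsequence of $\nu_n$ converges locally to a probability measure $\nu$, which is a Gibbs measure and satisfies \eqref{Top}.

By \eqref{Top} and \eqref{Gen}, the flat path $\gamma\equiv z$ has $\nu$-mass at most
\[
\lim_{r\to-\infty}\mathbf P(L_1(r)\ge z)=0.
\]
Similarly, the diagonal path $\gamma(r)=z+r$ has $\nu$-mass at most
\[
\lim_{r\to\infty}\mathbf P(L_1(r)-r\ge z)=0.
\]
There are only countably many straight paths, so $\nu$ gives them total mass zero. This contradicts Theorem \ref{Main}.\qed

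\end{document}
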